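# The irreducible decomposition of the SU(2) quantum representations at every level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decompose the SU(2) Witten–Reshetikhin–Turaev representation of the mapping class group of a closed surface, for every genus $g\ge2$ and every level $k$. It is multiplicity free, and the number of summands is the number of ADE Dynkin diagrams with Coxeter number $k+2$. This proves a conjecture of Andersen and Fjelstad, and shows that the SO(3) representations are irreducible at every odd level. The main tool is a Wronskian inequality for four-point conformal blocks, modelled on the work of Krauel, Shafiq and Wood on torus one-point functions.

## 1. Introduction

Fix $k\ge1$ and put $r=k+2$. Let $V_g$ be the space that the level $k$ SU(2) theory assigns to the closed oriented surface $\Sigma_g$. It is a projective unitary representation of the mapping class group. We determine its irreducible summands.

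### Previous results

- Roberts [Ro] proved that $V_g$ is irreducible when $r$ is prime.
- Blanchet, Habegger, Masbaum and Vogel [BHMV] found invariant subspaces for even $k\ge 4$. Andersen and Fjelstad [AF, Theorem 2] proved the following statement.

  **(AF)** *For even $k\ge4$ and every $g\geq 1$, $V_g$ is a direct sum of two nonzero subrepresentations. For $k=10,16,28$ it is a direct sum of three.*

  They asked whether these summands are irreducible for $g\ge2$, and conjectured that they are when $k$ is large.
- Korinman [Ko] settled $r=9$. In genus two he settled $r=2p$, $r=p^2$ and, under a numerical condition, $r=pq$, where $p,q$ are distinct odd primes. By computer he settled $r=15,33$ for $g\ge3$, and five even levels for $g=3$. He identified the possible vanishing of $6j$-symbols as the obstacle in higher genus.
- Koberda and Santharoubane [KS] proved irreducibility at all levels for surfaces with a marked point of colour $1$, and recorded the closed case as open.

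The recent rigidity and density theorems [Go, DGS] concern prime $r$, and use irreducibility as an input.

### New results

**Theorem.** *Let $g\ge2$ and $k\ge1$. Then $V_g$ is the direct sum of exactly $\ell(k)$ pairwise non-isomorphic irreducible representations, where*
$$
\ell(k)=\begin{cases}1&k\text{ odd, or }k=2,\\ 3&k=10,16,28,\\ 2&\text{otherwise.}\end{cases}
$$
*The vacuum vector, given by the empty handlebody, is cyclic if and only if $k$ is odd, or $k=2$, or $4\mid k$ and $k\neq16$.*

Thus the Andersen–Fjelstad conjecture holds, with no lower bound on the level. The theorem is unaffected by Galois conjugation, so it holds for every choice of primitive root of unity. For odd $r$ the SO(3) representation is a tensor factor of $V_g$ (see [BHMV] and [Ko, §1]). This gives:

**Corollary.** *For every odd $r\ge3$ and every $g\ge2$, the SO(3) quantum representation of the mapping class group of $\Sigma_g$ is irreducible.*

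### Method

At composite $r$, many colours can share a Dehn twist eigenvalue $e^{2\pi ih}$, and Roberts's argument fails. The conformal weights $h$ themselves remain distinct, and a Wronskian detects them.

We take this idea from Krauel, Shafiq and Wood [KSW, §4]. They find the least depth at which an $\mathfrak{sl}_2$ torus one-point block is nonzero. Evaluating there gives scalar functions with known, distinct leading exponents, which they compare with Mason's Wronskian inequality [Ma]. (Wronskians in conformal field theory go back to [MMS].)

We carry out the analogous construction on the four-holed sphere, and apply the inequality to an arbitrary *subrepresentation*. It forces the subrepresentation to involve a small colour. Iterating, we show that three explicit vectors generate $V_g$. We then bound the action of the commutant on these vectors. The exceptional levels come out of elementary arithmetic, and the ADE classification of modular invariants is not used.

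## 2. Standard facts

We use the unitary modular functor of the category of integrable level $k$ modules of $\widehat{\mathfrak{sl}}_2$. See [BK], and see [AU] for its identification with the skein model. A *subrepresentation* is a subspace invariant under all Dehn twists. The commutant of the Dehn twists on $V_g$ is denoted $\mathcal A_g$. It commutes with every mapping class.

**Colours.** A colour is an integer $0\le a\le k$. Put
$$
h_a=\frac{a(a+2)}{4r},\qquad \theta_a=e^{2\pi ih_a},\qquad \|a\|=\min(a,k-a).
$$
Let $[a]$ be the set of colours $b$ with $\theta_b=\theta_a$, that is, with $(b+1)^2\equiv(a+1)^2 \pmod{4r}$. The following facts are immediate.

- **(T1)** All colours in $[a]$ have the same parity, and $a+2\notin[a]$.
- **(T2)** A colour $2n$ lies in $[0]$ if and only if $r\mid n(n+1)$.
- **(T3)** $k-a\in[a]$ if and only if $r\equiv2(a+1)\pmod 4$.

**Curves.** A simple closed curve $\gamma$ splits $V_g$ orthogonally according to the colour on $\gamma$. The Dehn twist $t_\gamma$ acts by $\theta_a$ on the summand of colour $a$. These splittings are compatible for disjoint curves, and mapping classes transport them.

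For a pants decomposition, the nonzero joint summands are lines. They are indexed by the *admissible* colourings: the three colours on each pair of pants satisfy the triangle inequalities and have even sum at most $2k$.

A colouring of some disjoint curves *occurs* in a vector or subspace if the orthogonal projection of that vector or subspace to the corresponding summand is nonzero.

**Factorization.** Such a summand is the tensor product of the spaces of the pieces of the cut surface, compatibly with Dehn twists in the pieces. A boundary component of colour $0$ may be capped off.

A *cut system* is an ordered set of $g$ disjoint curves with connected complement. The mapping class group is transitive on cut systems. Fix one, $\alpha_1,\dots,\alpha_g$. For $1\le h\le g$, identify $V_h$ with the summand of $V_g$ where $\alpha_{h+1},\dots,\alpha_g$ have colour $0$. Let $\pi_h$ be the projection onto it.

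Every curve on $\Sigma_h$ can be moved off the capping discs. Hence $\pi_h$ sends subrepresentations to subrepresentations, and $\pi_h\Phi|_{V_h}\in\mathcal A_h$ for $\Phi\in\mathcal A_g$.

The space $V_1\subset V_g$ has an orthonormal basis $u_0,\dots,u_k$, where $u_a$ spans the summand with colours $(a,0,\dots,0)$ on the cut system. The vacuum vector is $u_0$. Up to scalars, the mapping class group of the torus acts on $V_1$ by
$$
T=\operatorname{diag}(\theta_a),\qquad S_{ab}=\sqrt{2/r}\,\sin\frac{\pi(a+1)(b+1)}r .
$$

**Four-holed spheres.** Let $V(a,b,c,d)$ be the space of a four-holed sphere with these boundary colours, and let $N\geq 1$ be its dimension. Choose three curves, meeting pairwise twice, that realize the partitions
$$
(ab|cd),\qquad (bc|ad),\qquad (ac|bd).
$$
We call them the $x$-, $y$- and $z$-*channels*. Up to scalars, any two of the twists $t_x,t_y,t_z$ generate the action.

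The $x$-channel gives an orthonormal basis with colours $x_0+2s$, for $0\le s<N$, where $x_0=\max(|a-b|,|c-d|)$. We call $s$ the *index*. The other two channels are similar, with lowest colours $y_0$ and $z_0$.

**Lemma 2.1.**

1. *The vector of index $0$ in one channel has all its coordinates nonzero in each other channel.*
2. *Let $C$ act by $2\cos(\pi(x+1)/r)$ on the $x$-channel vector of colour $x$. In each other channel, $C$ is tridiagonal, and all entries adjacent to the diagonal are nonzero.*
3. *There is an isomorphism $V(a,b,c,d)\cong V(k-a,k-b,c,d)$ that preserves $x$-colours and subrepresentations.*

*Proof.* (1) Up to nonzero factors, the coordinates are quantum $6j$-symbols in which one triangle inequality is an equality. The Racah sum [KR] then has a single term. This term is a ratio of quantum factorials $[n]!$ with $n\le k+1$, so it is nonzero.

(2) The operator $C$ inserts a loop of colour $1$ along the $x$-curve. This loop meets each other channel curve twice, so it changes that colour by $0$ or $\pm2$. The operator $C$ is Hermitian with simple spectrum. By (1), the vector of index $0$ in the other channel is cyclic for $C$. So no entry adjacent to the diagonal vanishes.

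(3) The object $J$ of colour $k$ satisfies $J\otimes J\cong\mathbf 1$, and tensoring with $J$ sends colour $a$ to $k-a$. Insert $J\otimes J$ between the first two factors in $\operatorname{Hom}(\mathbf 1,a\otimes b\otimes c\otimes d)$. This preserves $x$-colours and sends the $y$-colour $y$ to $k-y$. We have $\theta_{k-y}=i^k(-1)^y\theta_y$, and the parity of $y$ is fixed. So $t_x$ and $t_y$ are intertwined up to scalars. ∎

In genus two we also fix a curve $\alpha_3$ such that $\alpha_1,\alpha_2,\alpha_3$ is a pants decomposition by nonseparating curves. Then $u_a$ has colours $(a,0,a)$. Any two of these curves form a cut system, whose complement is a four-holed sphere. We take the third curve as its $x$-channel. One of the other two channel curves is nonseparating, and one is separating.

## 3. Two Wronskian inequalities

**Proposition 3.1.** *Let $U\ne0$ be a subrepresentation of $V(a,b,c,d)$, and let $x$ be the least $x$-colour occurring in $U$. Then*
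$$
\frac{x-x_0}{2}+h_x+h_{y_0}+h_{z_0}\ \le\ h_a+h_b+h_c+h_d. \tag{1}
$$

*Proof.* Write $H$ for the right side of (1). Let $L_a$ be the simple $\mathfrak{sl}_2$-module of dimension $a+1$, and put
$$
E=(L_a\otimes L_b\otimes L_c\otimes L_d)^{\mathfrak{sl}_2}.
$$
Let $A_x$ act on $E$ by $h_n$ on the part coming from $L_n\subset L_a\otimes L_b$. (Here $n$ may exceed $k$.) Define $A_y$ and $A_z$ in the same way. The Casimir identity gives $A_x+A_y+A_z=H$.

Let $v_0,v_1,\dots$ be an eigenbasis of $A_x$, with the strictly increasing eigenvalues $\eta_s=h_{x_0+2s}$. The least eigenvalues of $A_y$ and $A_z$ are $h_{y_0}$ and $h_{z_0}$.

We use the standard realization of $V(a,b,c,d)$ by products of two intertwining operators [TK, BK]. It embeds $V(a,b,c,d)$ in the space of $E$-valued solutions of the Knizhnik–Zamolodchikov equation
$$
G'(\zeta)=\Big(\frac{A_z}{\zeta}+\frac{A_y}{\zeta-1}\Big)G(\zeta). \tag{2}
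$$
Here the colours $a,c,b,d$ sit at $0,\zeta,1,\infty$, and the usual correlator has been multiplied by $\zeta^{h_a+h_c}(\zeta-1)^{h_b+h_c}$. Subrepresentations correspond to monodromy-invariant subspaces. The $x$-channel vector of index $s$ corresponds, up to a nonzero factor, to a solution
$$
G_s=\zeta^{H-\eta_s}\sum_{n\ge0}g_n\zeta^{-n},\qquad g_0=v_s,\qquad |\zeta|>1.
$$

*Step 1: the $v_0$-coordinate of $G_s$ first appears at depth $s$.*

In the basis $(v_s)$, the operator $A_y$ is tridiagonal with nonzero entries adjacent to the diagonal. To see this, note that $rA_y$ is a constant plus the Casimir pairing of the $\mathfrak{sl}_2$-actions on $L_b$ and $L_c$. By the Wigner–Eckart theorem it changes the index by at most one. Each entry adjacent to the diagonal is a nonzero multiple of a product of two reduced matrix elements. If one of these vanished, $L_a\otimes L_b$ or $L_c\otimes L_d$ would be reducible under $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$.

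Equation (2) gives
$$
(A_x-\eta_s-n)\,g_n=A_y(g_0+\dots+g_{n-1}).
$$
For $p<s$, the operator on the left multiplies $v_p$ by $\eta_p-\eta_s-n\neq0$. By induction, for $0\le n\le s$ the first nonzero coordinate of $g_n$ has index exactly $s-n$. Hence the $v_0$-coordinate of $G_s$ is
$$
c_s\,\zeta^{H-\eta_s-s}\big(1+O(\zeta^{-1})\big),\qquad c_s\neq0. \tag{3}
$$

*Step 2: the Wronskian.*

Let $m=\dim U$. Choose a basis of $U$ whose first nonzero $x$-coordinates have indices $s_1<\dots<s_m$. Thus $s_1=(x-x_0)/2$. Let $f_1,\dots,f_m$ be the $v_0$-coordinates of the corresponding solutions. By (3) they have distinct leading exponents at infinity, so their Wronskian $W$ is nonzero.

Their span is monodromy invariant, and (2) is Fuchsian with real exponents. Therefore
$$
W=\zeta^\alpha(\zeta-1)^\beta P(\zeta),
$$
where $\alpha,\beta$ are real and $P$ is a polynomial with $P(0)P(1)\ne0$.

Near $0$, each $f_i$ is a finite sum of terms $\zeta^\eta(\log\zeta)^p\varphi(\zeta)$, with $\eta\ge h_{z_0}$ and $\varphi$ holomorphic. The analogous statement holds near $1$. Hence
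$$
\alpha\ge mh_{z_0}-\binom m2,\qquad \beta\ge mh_{y_0}-\binom m2 .
$$
At infinity we use (3), together with $s_i\ge s_1+i-1$ and $\eta_{s_i}\ge h_x$. This gives
$$
\alpha+\beta\le\sum_{i=1}^m(H-\eta_{s_i}-s_i)-\binom m2\le m(H-h_x-s_1)-2\binom m2 .
$$
Combine these inequalities and divide by $m$. ∎

The dimension of $U$ has cancelled in (1), so the inequality can be applied to a subrepresentation about which nothing is known.

The second inequality is Mason's inequality for torus functions with vacuum insertion; compare [KSW, §2.1].

**Proposition 3.2.** *Let $U\neq0$ be a subrepresentation of $V_1$, and let $\mu$ be the least colour occurring in $U$. Then $r\ge6\mu+2$.*

*Proof.* The level $k$ characters
$$
\chi_a=q^{(a+1)^2/4r-1/8}\big(a+1+O(q)\big)
$$
transform by $S$ and by a scalar multiple of $T$. So $U$ gives an $\mathrm{SL}_2(\mathbb Z)$-invariant space of functions, of dimension $m=\dim U$.

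Its Wronskian is nonzero and holomorphic on the upper half-plane. It is modular of weight $m(m-1)$, with a character. By the valence formula, its order at the cusp is at most $m(m-1)/12$. An echelon basis of $U$ therefore gives
$$
\sum_{i=1}^m\Big(\frac{(\mu+i)^2}{4r}-\frac18\Big)\le\frac{m(m-1)}{12}.
$$
By convexity and the inequality of arithmetic and geometric means,
$$
\frac{r(2m+1)}6\ge\Big(\mu+\frac{m+1}2\Big)^2\ge\Big(\mu+\frac14\Big)(2m+1).
$$
Thus $r\ge6\mu+\frac32$. ∎

## 4. Descent

**Lemma 4.1.** *Let $a,b,c,d$ be positive colours with maximum $M$, and let $U\ne0$ be a subrepresentation of $V(a,b,c,d)$. One of the following holds.*

1. *An $x$-colour less than $M$ occurs in $U$.*
2. *The least $x$-colour occurring in $U$ is $M$. One of the pairs $(a,b)$, $(c,d)$ equals $(M,2)$ up to order. In each of the other two channels, a colour less than $M$ occurs in $U$.*

*Proof.* Let $x$ be the least $x$-colour occurring in $U$, and suppose $x\ge M$.

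If $a+b>k$, use Lemma 2.1(3) to replace $(a,b)$ by $(k-a,k-b)$. Do the same for $(c,d)$. Each pair now has sum at most $k$. A replaced pair consists of colours less than $M$, possibly zero.

Relabel so that $a\ge b$, $c\ge d$ and $a-b\ge c-d$. Then
$$
x_0=a-b,\qquad y_0\ge|c-b|,\qquad z_0\ge|d-b|,
$$
and $x=a+e$ with $e\ge0$. Put $Q(n)=n(n+2)$. Multiplying (1) by $4r$ gives
$$
2r(b+e)+Q(a)+Q(c-b)+Q(d-b)\le Q(a)+Q(b)+Q(c)+Q(d).
$$
This simplifies to
$$
2re+2b(k-c-d)+b(b-2)\le0 .
$$
Since $c+d\le k$ and $b(b-2)\ge-1$, we get $e=0$ and $b\le2$.

Now $a=x\ge M$. So the pair $(a,b)$ was not replaced, $a=x=M$, and $b>0$. Also $b=x-x_0$ is even, so $b=2$.

Only the $x$-colours $M$ and $M+2$ can therefore occur in $U$. By (T1), $U$ contains the $x$-channel vector of colour $M$.

Return to the original boundary colours. By Lemma 2.1(1), the colours $y_0$ and $z_0$ occur in this vector. Each is a difference of two numbers in $[1,M]$, so each is less than $M$. ∎

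Call a pants decomposition of $\Sigma_g$, $g\geq2$, *nonseparating* if each of its curves is nonseparating. Each curve then lies between two distinct pairs of pants, whose union is a four-holed sphere. The four boundary curves of this sphere are the *neighbours* of the curve.

**Lemma 4.2.** *Let $U\subset V_g$ be a subrepresentation, and suppose a colouring of a nonseparating pants decomposition occurs in $U$. Let $\gamma$ be a curve whose neighbours have positive colours with maximum $M$. Then $\gamma$ can be replaced by a nonseparating channel curve, possibly $\gamma$ itself, of colour less than $M$, so that the new colouring occurs in $U$. The other colours are unchanged.*

*Proof.* Fix the other colours and project $U$ to the resulting four-holed sphere space. The image is a nonzero subrepresentation. Apply Lemma 4.1 with $\gamma$ as the $x$-curve.

In case (1), keep $\gamma$. In case (2), note that the three channel curves sum to zero in $H_1(\Sigma_g;\mathbb Z/2)$. Since $\gamma$ is nonseparating, so is one of the other two, and we use that one. ∎

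**Proposition 4.3.** *Every nonzero subrepresentation $U\subset V_g$ satisfies $\pi_1U\neq0$.*

*Proof.* Let $g\ge2$. Among all colourings of nonseparating pants decompositions that occur in $U$, choose one with the least sum of colours. If all its colours were positive, Lemma 4.2 applied to a curve of largest colour would lower the sum.

So colour $0$ occurs on a nonseparating curve. Moving this curve to $\alpha_g$ gives $\pi_{g-1}U\neq0$. Now use induction on $g$. ∎

For a nonzero subrepresentation $U$ we may therefore define
$$
\mu(U)=\min\{a: U\not\perp u_a\}.
$$
We have $\mu(\pi_hU)=\mu(U)$. Proposition 3.2 gives
$$
r\ge6\mu(U)+2. \tag{4}
$$

In genus two the descent is a Euclidean algorithm.

**Lemma 4.4.** *Let $U\subset V_2$ be a subrepresentation. If a colour $a>0$ occurs in $U$ on a nonseparating curve, then $\mu(U)\le a$.*

*Proof.* Some colouring $(a,b)$ of a cut system occurs in $U$. While both colours are positive, Lemma 4.2 supplies a third nonseparating curve whose colour is less than the larger one. Replace a curve of larger colour by this third curve.

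Each step lowers the sum and retains the smaller colour. The process ends at a cut system coloured $(\mu,0)$ with $\mu\le a$. ∎

## 5. Three vectors generate

The next lemma is the classical positivity argument for Gauss and Radau quadrature.

**Lemma 5.1.** *Suppose $N=\dim V(a,b,c,d)\ge2$. Let $w\neq0$ be an eigenvector of $t_x$ in which exactly $m$ $x$-colours occur. In each other channel, an index $n$ with $1\le n\le2m$ occurs in $w$. If the $x$-index $0$ occurs in $w$, one can take $n\le2m-1$.*

*Proof.* By (T1), $m<N$. Let $C$ be as in Lemma 2.1, and let $\lambda_1>\dots>\lambda_m$ be its eigenvalues occurring in $w$.

If the $x$-index $0$ occurs, then $\lambda_1$ is the largest eigenvalue of $C$, and we put
$$
B=(\lambda_1-C)\prod_{i>1}(C-\lambda_i)^2,\qquad D=2m-1.
$$
Otherwise put $B=\prod_i(C-\lambda_i)^2$ and $D=2m$.

In both cases $B$ is positive semidefinite, $B\ne0$, and $Bw=0$. Write $B$ as a matrix in the other channel. By Lemma 2.1,
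$$
B_{00}>0,\qquad B_{ij}=0\ \text{ if }|i-j|>D,\qquad B_{ij}\neq0\ \text{ if }|i-j|=D.
$$
Suppose no index in $[1,D]$ occurs in $w$. Then $0=(Bw)_0=B_{00}w_0$, so $w_0=0$. The least index $i$ occurring in $w$ therefore exceeds $D$. But then $(Bw)_{i-D}=B_{i-D,i}\,w_i\ne0$, a contradiction. ∎

**Lemma 5.2.** *Suppose a subrepresentation $U\subset V_1$ contains a nonzero vector $w\in\langle u_a,u_{k-a}\rangle$. Then $\mu(U)\le1$. If $\mu(U)=1$, then $w$ is a multiple of $u_a-u_{k-a}$.*

*Proof.* We have $S_{0a}=S_{0,k-a}>0$. So if $Sw\perp u_0$, then $a\ne k/2$ and $w$ is a multiple of $u_a-u_{k-a}$. In that case $S_{1a}=-S_{1,k-a}\neq0$, so $Sw\not\perp u_1$. ∎

**Proposition 5.3.** *For $g\ge2$, every nonzero subrepresentation $U\subset V_g$ has $\mu(U)\le2$.*

*Proof.* Applying $\pi_2$, we may assume $g=2$. Suppose $\mu=\mu(U)\ge3$.

Project $U$ to the summand $V(\mu,\mu,\mu,\mu)$ where $\alpha_1$ and $\alpha_3$ have colour $\mu$. The $x$-colour $0$ occurs in the image. So the image contains a $t_x$-fixed vector $w$ in which this colour occurs. Let $m$ be the number of $x$-colours occurring in $w$.

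Each of these colours has the form $2n$, with $n\le\mu$ and $r\mid n(n+1)$. Hence
$$
(m-1)r\le\mu(\mu+1).
$$
By Lemma 5.1, a positive colour at most $4m-2$ occurs on the other nonseparating channel curve. Lemma 4.4 gives $\mu\le4m-2$, so $m\ge2$. Using (4), we obtain
$$
6(m-1)<\mu+1\le4m-1 .
$$
This forces $m=2$ and $\mu=6$. Then $r\ge38$, and $r\mid n(n+1)$ for some $1\le n\le6$. So $r=42$.

For $r=42$ we have $[6]=\{6,34\}=\{6,k-6\}$. Since $\pi_1U$ is $T$-invariant, it contains a nonzero vector of $\langle u_6,u_{k-6}\rangle$. This contradicts Lemma 5.2. ∎

## 6. An arithmetic lemma

Let $\omega$ be the number of distinct primes dividing $r$. For $j=1,2,3$, let $R_j$ be the number of solutions of $t(t+j)=0$ in $\mathbb Z/r$.

Each $b\in[j-1]$ gives two solutions $t=(\pm(b+1)-j)/2$, and all these solutions are distinct. So
$$
2\,\#[j-1]\le R_j. \tag{5}
$$
The number $R_j$ is a product of local factors, one for each prime power $p^e$ exactly dividing $r$. The factor is $2$ if $p\nmid j$. If $p=j$, it is $1$, $p$ or $2p$ according as $e=1$, $e=2$ or $e\ge3$.

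**Lemma 6.1.** *Let $n\ge1$ satisfy $r\mid n(n+1)$.*

1. *If $n<2^\omega$, then $r\in\{6,12,30,42,210\}$.*
2. *If $\mu\in\{1,2\}$ and $r\ge6\mu+2$, then $n>2\,\#\big([\mu]\setminus\{\mu,k-\mu\}\big)$.*

*Proof.* (1) For $\omega\ge5$ we have $r\ge2310\cdot13^{\omega-5}>4^\omega>n(n+1)$, which is impossible. For $\omega=1$ we would have $r\le2$.

For $\omega=2,3,4$, the numbers $n(n+1)$ with $n<2^\omega$ and at least $\omega$ distinct prime factors are $\{6,12\}$, $\{30,42\}$ and $\{210\}$ respectively. The claim follows.

(2) Suppose not, and put $j=\mu+1$. By (5) and (T3),
$$
n\le R_j-2,\qquad\text{and}\qquad n\le R_j-4\ \text{ if } r\equiv2j \pmod 4 .
$$
There are four cases. Each ends in a contradiction.

*Case $R_j\le2^\omega$.* By (1), $r$ is $12$, $30$, $42$ or $210$. Then $R_j$ is at most $4,4,4,8$ respectively. So $n(n+1)<r$.

*Case $j=2$ and $8\mid r$.* Here $n\le2^{\omega+1}-4$ and $n\equiv0,-1\pmod 8$. So $\omega\ge3$.

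- If $\omega=3$, then $n\in\{7,8\}$ and $n(n+1)<120\le r$.
- If $\omega=4$, then $n(n+1)\le812<840\le r$.
- If $\omega\ge5$, then $n(n+1)<4^{\omega+1}<9240\cdot13^{\omega-5}\le r$.

*Case $j=3$, $9\mid r$ and $27\nmid r$.* Here $R_3=3\cdot2^{\omega-1}$ and $n\equiv0,-1\pmod 9$. So $\omega\ge3$.

- If $\omega=3$, then $n\in\{8,9\}$ and $r\ge90$. This forces $r=90$ and $n=9$. But $90\equiv2j\pmod4$, which gives $n\le8$.
- If $\omega\ge4$, then $n(n+1)<R_3^2=576\cdot4^{\omega-4}<630\cdot11^{\omega-4}\le r$.

*Case $j=3$ and $27\mid r$.* Here $R_3=3\cdot2^\omega$ and $n\equiv0,-1\pmod{27}$. So $\omega\ge4$.

- If $\omega=4$, then $n\in\{26,27\}$ and $n(n+1)<1890\le r$.
- If $\omega\ge5$, then $n(n+1)<R_3^2=9216\cdot4^{\omega-5}<20790\cdot13^{\omega-5}\le r$. ∎

## 7. The action of the commutant on $u_0,u_1,u_2$

We first reduce to low genus, by a second descent.

**Lemma 7.1.** *Let $g\ge2$ and $\Phi\in\mathcal A_g$.*

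1. *If $\Phi u_0\ne0$, then $\pi_1\Phi u_0\ne0$.*
2. *If $\mu\in\{1,2\}$ and $\Phi u_\mu\ne0$, then $\pi_2\Phi u_\mu\ne0$.*

*Proof.* By induction it suffices to show that $\Phi u_\mu\neq0$ implies $\pi_{g-1}\Phi u_\mu\ne0$. Here either $\mu=0$ and $g\ge2$, or $\mu\in\{1,2\}$ and $g\ge3$.

Take a pants decomposition whose dual graph is a necklace of $g-1$ beads, each bead being a pair of parallel edges. This decomposition is nonseparating. Let $u$ be the basis vector with colour $\mu$ on the two edges of the first bead and colour $0$ elsewhere.

Let $\varepsilon$ be any edge of colour $0$ in $u$. Choose a spanning tree that avoids $\varepsilon$ and, if $\mu\neq0$, contains an edge of the first bead. The edges outside this tree form a cut system. We can order it so that $\varepsilon$ comes last and $u$ has colours $(\mu,0,\dots,0)$.

So some mapping class sends $u$ to a multiple of $u_\mu$ and sends $\varepsilon$ to $\alpha_g$. In particular, $w=\Phi u\ne0$.

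It now suffices to show that colour $0$ occurs in $w$ on some edge. Indeed, $w$ and $u$ have the same twist eigenvalues on all edges, and $\theta_1,\theta_2\ne1$. So such an edge also has colour $0$ in $u$.

Every edge has a neighbour of colour $0$ in $u$. The corresponding four-holed sphere space containing $u$ is therefore one-dimensional. Hence $u$, and so also $w$, is an eigenvector of every twist in that four-holed sphere. Thus, if we fix the colours of all edges but one, the projection of $w$ spans a subrepresentation of the resulting space.

Choose a colouring occurring in $w$ with the least sum, and suppose all its colours are positive. Apply Lemma 4.1 at an edge of largest colour. Minimality excludes case (1). In case (2), minimality shows that some pair of pants has colours $(M,M,2)$.

However, the twist eigenvalues of $w$ on each pair of pants have the form $(\theta,\theta,1)$, up to order. This forces $\theta_2=1$, contrary to (T1). ∎

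Define
$$
\ell_0(k)=1+\mathbf 1_{4\mid k}+\mathbf 1_{k\in\{10,28\}} .
$$

**Proposition 7.2.** *For $g\ge2$, we have $\dim\mathcal A_gu_0\le\ell_0(k)$.*

*Proof.* By Lemma 7.1, $\pi_1$ is injective on $\mathcal A_gu_0$. It therefore suffices to bound the dimension of $\pi_1\mathcal A_2u_0$. This space lies in the span of the $u_\nu$ with $\nu\in[0]$.

Let $w\in\mathcal A_2u_0$. Like $u_0$, it is fixed by every twist in the complement of any two of $\alpha_1,\alpha_2,\alpha_3$.

Suppose a colouring $(\nu,0,\nu)$ with $\nu\notin\{0,k\}$ occurs in $w$. Project $w$ to $V(\nu,\nu,\nu,\nu)$, whose channel colours are $0,2,\dots,2\|\nu\|$. Let $m$ be the number of $x$-colours that occur. By (5), $m\le2^{\omega-1}$.

Lemma 5.1 and (T2) give an integer $n$ with
$$
1\le n\le2m-1,\qquad r\mid n(n+1).
$$
By Lemma 6.1(1), $r\in\{6,12,30,42,210\}$. Three of these values are impossible.

- If $r=6$, then $[0]=\{0,k\}$.
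- If $r=42$, then $[0]=\{0,12,28,40\}$. So $\|\nu\|=12$, $m\le2$ and $n\le3$. Hence $n(n+1)<r$.
- If $r=210$, then $[0]=\{0,28,40,70,138,168,180,208\}$. So $\|\nu\|\le70$, $m\le5$ and $n\le9$. Hence $n(n+1)<r$.

For $r\ne12,30$ we conclude that $\pi_1w\in\langle u_0,u_k\rangle$. By (T3), $u_k$ can appear only if $4\mid k$. This gives the bound. For $r=12$ the bound holds because $[0]=\{0,6\}$.

Finally let $r=30$, so that $[0]=\{0,10,18,28\}$. Fix colours $a,b\in\{10,18\}$ on two of the three curves. Exactly three members of $[0]$ are admissible on the third curve: they are $0,10,18$ if $a=b$, and $10,18,28$ otherwise.

Suppose the corresponding projection of $w$ is nonzero, and that $m$ of these three colours occur in it. Apply Lemma 5.1 to the separating channel, whose lowest colour is $0$. It gives $1\le n\le2m$ with $30\mid n(n+1)$. So $n\ge5$ and $m=3$.

Thus, if one of these three colours occurs, then all of them do. It follows that the colourings
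$$
(10,0,10),\quad(10,18,10),\quad(18,18,10),\quad(18,18,18),\quad(18,0,18)
$$
either all occur in $w$ or all fail to occur. In particular $u_{10}\notin\pi_1\mathcal A_2u_0$, so this space has dimension at most $3$. ∎

**Proposition 7.3.** *Let $\mu\in\{1,2\}$, $r\ge6\mu+2$ and $w\in\mathcal A_2u_\mu$.*

1. *Only the colours $0$ and $k$ can occur in $w$ on $\alpha_2$.*
2. *We have $\pi_1w\in\langle u_\mu,u_{k-\mu}\rangle$, unless $(r,\mu)=(18,2)$. In that case $\pi_1w\in\langle u_2,u_8,u_{14}\rangle$.*

*Proof.* All colours occurring in $w$ on $\alpha_1$ or $\alpha_3$ lie in $[\mu]$. We first note that
$$
a\in[\mu]\ \text{ and }\ \|a\|\le2\quad\Longrightarrow\quad\|a\|=\mu. \tag{6}
$$
Indeed, $r$ divides $(\mu+1)^2-(\|a\|+1)^2$, whose absolute value is less than $6\mu+2$.

(1) Suppose $(a,\nu,c)$ occurs in $w$ with $\nu\notin\{0,k\}$. Project $w$ to the summand $V(a,\nu,a,\nu)$ where $\alpha_1,\alpha_2$ have colours $a,\nu$. Let $m$ be the number of colours occurring on $\alpha_3$ in this projection.

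The separating channel has colours $2n$ with $0\le n\le\min(\|a\|,\|\nu\|)$. By (6), the dimension is at least two. The separating curve has colour $0$ in $u_\mu$, so its twist fixes $w$. Lemma 5.1 gives an $n$ with
$$
1\le n\le\min(2m,\|a\|),\qquad r\mid n(n+1).
$$
Since $r\ge8$, we get $\|a\|\ge n\ge3$.

Exchanging the roles of $\alpha_1$ and $\alpha_3$ gives $\|c\|\ge3$. This applies to each of the $m$ colours $c$, so they all lie in $[\mu]\setminus\{\mu,k-\mu\}$. Now $n\le2m$ contradicts Lemma 6.1(2).

(2) Suppose $(a,0,a)$ occurs in $w$.

First let $a=k/2$. Put $s=r/2$ and $j=\mu+1$, so that $s>j$. The condition $a\in[\mu]$ reads $s^2\equiv j^2\pmod{8s}$. Hence $s\mid j^2$, and so $s=j^2$. The congruence then fails for $j=2$. For $j=3$ we get $r=18$ and $a=8$.

Now let $a\neq k/2$, so that $(a,k,a)$ is not admissible. By (1), the projection of $w$ to $V(a,a,a,a)$ is a nonzero multiple of the $x$-channel vector of colour $0$. By Lemma 2.1(1), all the $y$-colours $0,2,\dots,2\|a\|$ occur in it.

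The operator $\prod_{n=0}^\mu(t_y-\theta_{2n})$ kills $u_\mu\in V(\mu,\mu,\mu,\mu)$, so it kills $w$. If $\|a\|>\mu$, it follows that $\theta_{2\mu+2}=\theta_{2n}$ for some $n\le\mu$. Then $r$ divides
$$
(\mu+1)(\mu+2)-n(n+1),
$$
which is positive and less than $6\mu+2$. This is impossible. So $\|a\|\le\mu$, and (6) gives $\|a\|=\mu$. ∎

## 8. Proof of the theorem

Fix $g\ge2$. Let $V^0\subset V_g$ be the subrepresentation generated by $u_0$, and let $V'$ be its orthogonal complement.

Put $\ell_1(k)=1$ if $r=18$, or if $4\mid r$ and $r\ge8$. Put $\ell_1(k)=0$ otherwise. Then
$$
\ell(k)=\ell_0(k)+\ell_1(k).
$$

**Proposition 8.1.** *If $V'\neq0$, then $\ell_1(k)=1$ and $V'$ is irreducible.*

*Proof.* Let $U\subset V'$ be a nonzero subrepresentation, and put $\mu=\mu(U)$. By Proposition 5.3 and (4), we have $\mu\in\{1,2\}$ and $r\ge6\mu+2$.

Let $P_U\in\mathcal A_g$ be the orthogonal projection onto $U$. The vector $\pi_1P_Uu_\mu$ lies in $\pi_1U$ and is an eigenvector of $T$. It is nonzero because $\langle u_\mu,P_Uu_\mu\rangle>0$.

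Suppose $(r,\mu)\ne(18,2)$. Proposition 7.3(2) and Lemma 5.2 show that $\mu=1$ and that this vector is a multiple of $u_1-u_{k-1}$. Then (T3) gives $4\mid r$. So we are in one of two cases:

- **(D)** $4\mid r$, $r\ge8$ and $\mu=1$;
- **(E)** $r=18$ and $\mu=2$.

In particular $\ell_1(k)=1$. Moreover, $\mu(U)$ is the same number $\mu$ for every nonzero subrepresentation $U\subset V'$. No such $U$ is orthogonal to $u_\mu$, so the projection of $u_\mu$ to $V'$ generates $V'$.

Let $\mathcal B$ be the commutant of $V'$, with its elements extended by zero on $V^0$. Consider the linear map
$$
\mathcal B\longrightarrow\pi_1V',\qquad \Phi\longmapsto\pi_1\Phi u_\mu .
$$

*Its image has dimension at most one.* In case (D), Proposition 7.3(2) and Lemma 5.2 place the image in $\langle u_1-u_{k-1}\rangle$. In case (E), the image lies in $\langle u_2,u_8,u_{14}\rangle$. By Lemma 5.2 it meets the plane $\langle u_2,u_{14}\rangle$ only in $0$.

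*It is injective.* Let $0\neq\Phi\in\mathcal B$. Then $\Phi u_\mu\neq0$, so $w=\pi_2\Phi u_\mu\ne0$ by Lemma 7.1. Suppose that $\pi_1w=0$. By Proposition 7.3(1), only the colour $k$ occurs in $w$ on $\alpha_2$. Since $t_{\alpha_2}w=w$, we get $\theta_k=1$. This excludes case (D).

In case (E), take a separating channel curve in the complement of $\alpha_1$ and $\alpha_2$. It has colour $0$ in $w$, because $(k,k,\lambda)$ is admissible only for $\lambda=0$. Thus
$$
w=v\otimes u_k\in V_1\otimes V_1,\qquad v\neq0.
$$
Apply $S$ in the second handle. Since $S_{1k}\ne0$, colour $1$ occurs on $\alpha_2$ in $\pi_2V'$. Lemma 4.4 then gives $\mu(V')\le1$, a contradiction.

Hence $\dim\mathcal B=1$. As $V'$ is unitary, it is irreducible. ∎

We can now count. Let the distinct irreducible constituents of $V^0$ have multiplicities $m_i\geq1$ in $V^0$, and multiplicities $n_i\ge m_i$ in $V_g$. An intertwiner $V^0\to V_g$ is determined by the image of $u_0$, and it extends by zero to an element of $\mathcal A_g$. So Proposition 7.2 gives
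$$
\sum_i m_i\le\sum_i m_in_i\le\ell_0(k).
$$
By Proposition 8.1, $V'$ has at most $\ell_1(k)$ irreducible summands. Therefore $V_g$ has at most $\ell(k)$ irreducible summands, counted with multiplicity.

It also has at least $\ell(k)$ summands. This is trivial when $\ell(k)=1$, and it is statement (AF) otherwise.

All the inequalities are therefore equalities. Every $n_i$ equals $1$, and $V'$ has exactly $\ell_1(k)\le1$ summands. Hence $V_g$ is multiplicity free with exactly $\ell(k)$ summands. Finally, $u_0$ is cyclic exactly when $\ell_1(k)=0$, which is the condition stated in the theorem. ∎

## References

- **[AF]** J. E. Andersen, J. Fjelstad, *Reducibility of quantum representations of mapping class groups*, Lett. Math. Phys. 91 (2010), 215–239; arXiv:0806.2539.
- **[AU]** J. E. Andersen, K. Ueno, *Construction of the Witten–Reshetikhin–Turaev TQFT from conformal field theory*, Invent. Math. 201 (2015); arXiv:1110.5027.
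- **[BHMV]** C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995), 883–927.
- **[BK]** B. Bakalov, A. Kirillov Jr., *Lectures on Tensor Categories and Modular Functors*, AMS, 2001.
- **[DGS]** R. Detcherry, P. Godfard, R. Santharoubane, *On the density and surjectivity of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2607.09633.
- **[Go]** P. Godfard, *Rigidity of SU(2) and SO(3) quantum representations of mapping class groups at prime levels*, arXiv:2511.19795.
- **[Ko]** J. Korinman, *Decomposition of some Witten–Reshetikhin–Turaev representations into irreducible factors*, SIGMA 15 (2019), 011.
- **[KR]** A. N. Kirillov, N. Yu. Reshetikhin, *Representations of the algebra $U_q(sl(2))$, $q$-orthogonal polynomials and invariants of links*, in Infinite-Dimensional Lie Algebras and Groups, World Scientific, 1989.
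- **[KS]** T. Koberda, R. Santharoubane, *Irreducibility of quantum representations of mapping class groups with boundary*, Quantum Topol. 9 (2018), 633–641.
- **[KSW]** M. Krauel, J. N. Shafiq, S. Wood, *The modular properties of $\mathfrak{sl}(2)$ torus 1-point functions*, arXiv preprint, March 2024.
- **[Ma]** G. Mason, *Vector-valued modular forms and linear differential operators*, Int. J. Number Theory 3 (2007), 377–390.
- **[MMS]** S. D. Mathur, S. Mukhi, A. Sen, *On the classification of rational conformal field theories*, Phys. Lett. B 213 (1988), 303–308.
- **[Ro]** J. Roberts, *Irreducibility of some quantum representations of mapping class groups*, J. Knot Theory Ramifications 10 (2001), 763–767.
- **[TK]** A. Tsuchiya, Y. Kanie, *Vertex operators in conformal field theory on $\mathbb P^1$ and monodromy representations of braid group*, Adv. Stud. Pure Math. 16 (1988), 297–372.
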